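# On the Beilinson–Bloch–Kato conjecture for Rankin–Selberg motives without admissibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Rankin–Selberg product of two conjugate self-dual cuspidal automorphic representations of $\mathrm{GL}_n$ and $\mathrm{GL}_{n+1}$, of minimal regular weight, over an arbitrary CM field. We show that its Bloch–Kato Selmer group vanishes whenever the central $L$-value is nonzero and each of the two $\ell$-adic Galois representations is irreducible over the $\ell$-adic cyclotomic tower. Nothing else is assumed about $\ell$, the residual representations, or the Galois image. For symmetric powers of modular elliptic curves without complex multiplication, the result holds for every prime $\ell$.

## 1. Introduction

This article concerns the analytic rank zero case of the Beilinson–Bloch–Kato conjecture for $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$ over a CM field. Liu, Tian, Xiao, Zhang and Zhu [LTXZZ] proved it at the primes they call admissible, provided that the field is not imaginary quadratic. We replace their seven conditions of admissibility by one irreducibility condition, and we allow every CM field.

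### 1.1. Main results

Let $F$ be a CM field with maximal totally real subfield $F^+$, and let $n\geq 2$. We begin with the most concrete statement.

**Theorem 1.1.1.** *Let $A$ and $A'$ be modular elliptic curves over $F^+$ without complex multiplication over $\overline F$. If $L(n,\mathrm{Sym}^{n-1}A_F\times\mathrm{Sym}^nA'_F)\neq0$, then for every prime $\ell$,*
$$H^1_f\big(F,\mathrm{Sym}^{n-1}H^1(A_{\overline F},\mathbb Q_\ell)\otimes\mathrm{Sym}^nH^1(A'_{\overline F},\mathbb Q_\ell)(n)\big)=0.$$

**Remark 1.1.2.** In [LTXZZ, Theorem 1.1.1], as in the later survey [LTXZZ25], finitely many $\ell$ are excluded, the curves must not be geometrically isogenous, and $F^+\neq\mathbb Q$.

Following [LTXZZ, Definition 1.1.3], a cuspidal automorphic representation $\Pi$ of $\mathrm{GL}_N(\mathbb A_F)$ is *relevant* if it is conjugate self-dual and its archimedean components are induced from $((z/|z|)^{1-N},(z/|z|)^{3-N},\dots,(z/|z|)^{N-1})$. Given $\iota\colon\mathbb C\simeq\overline{\mathbb Q}_\ell$, let $\rho_{\Pi,\iota}$ be its Galois representation. Write $\{n,n+1\}=\{n_0,n_1\}$ with $n_0=2r_0$ and $n_1=2r_1+1$.

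**Theorem 1.1.3.** *Let $\Pi_0,\Pi_1$ be relevant representations of $\mathrm{GL}_{n_0}(\mathbb A_F)$ and $\mathrm{GL}_{n_1}(\mathbb A_F)$. Let $\ell$ be any prime, and let $\iota\colon\mathbb C\simeq\overline{\mathbb Q}_\ell$ satisfy*

> **(Irr)** *the restrictions of $\rho_{\Pi_0,\iota}$ and $\rho_{\Pi_1,\iota}$ to $\mathrm{Gal}(\overline F/F(\zeta_{\ell^\infty}))$ are irreducible.*

*If $L(\frac12,\Pi_0\times\Pi_1)\neq0$, then $H^1_f(F,\rho_{\Pi_0,\iota}\otimes\rho_{\Pi_1,\iota}(n))=0$.*

**Remark 1.1.4.** Condition (Irr) says that each $\rho_{\Pi_\alpha,\iota}$ is irreducible and has no self-twist by a nontrivial character of $\mathrm{Gal}(F(\zeta_{\ell^\infty})/F)$.

1. There is no such self-twist if $F$ and $\Pi_\alpha$ are unramified above $\ell$. Hence (Irr) follows from conditions (L1), (L2) and (L4) of [LTXZZ, Definition 8.1.1], and Theorem 1.1.3 contains [LTXZZ, Theorem 1.1.5].
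2. The tensor product and the residual representations may be reducible. The prime $\ell$ may be $2$ or ramified. The Galois image need not contain any level-raising element.
3. The conjecture predicts the conclusion without (Irr). We do not prove that. Irreducibility is expected for all $\iota$.

**Theorem 1.1.5.** *Let $\Pi_0,\Pi_1$ be relevant with $L(\frac12,\Pi_0\times\Pi_1)\ne0$. The Selmer group in Theorem 1.1.3 vanishes*

1. *for all $\ell$ and $\iota$, if each $\Pi_\alpha$ is a twist of the Steinberg representation at some finite place;*
2. *for all $\ell$ above which $F,\Pi_0,\Pi_1$ are unramified and all $\iota$, if each $\Pi_\alpha$ is square-integrable at some finite place.*

Part (2) contains [LTXZZ, Theorem 1.1.7].

### 1.2. Road map for the article

We argue by contradiction. By the Gan–Gross–Prasad conjecture, now a theorem, a counterexample gives two eigenforms on definite unitary groups with nonzero period and nonzero Selmer group.

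In §5 we deform these forms by adding tame characters at Taylor–Wiles places. The period stays nonzero. By §2, the Selmer group stays nonzero along a hypersurface. After finitely many steps we reach a counterexample whose Galois image is very large. It is no longer classical, but is a limit of torsion eigenforms.

In §6 we rule out such a counterexample by level raising, with bounded error terms. The main input is §4. There we construct level-raising classes directly, from units on the Deligne–Lusztig varieties in the basic locus. This replaces the $R=T$ theorem used in [LTXZZ]. In §3 we supply uniform control of the cohomology of the Shimura varieties.

The level-raising method is due to Bertolini and Darmon [BD05], and Nekovář [Nek12] ran it with bounded errors for Shimura curves. From [LTXZZ] we take the semistable models and the first geometric reciprocity law. We also rely on the same consequences of the endoscopic classification. Among later works, Peng [Pen] treats a single $\mathrm{GL}_{2r}$ at admissible primes, and Lai and Skinner [LS] remove residual hypotheses in rank one with a different Euler system.

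Several other ideas are borrowed. Patching with ultrafilters is due to Scholze [Sch18], and Sweeting [Swe] applied it to Euler systems. Pan [Pan22] and Newton–Thorne [NT23] patch near a point of characteristic zero. Zhou [Zho] relates units on supersingular loci to level raising. Lemma 3.2.1 is a quantitative relative of the vanishing theorems of Boyer [Boy19] and Caraiani–Scholze [CS17]. Our use of matrix identities and congruence relations follows [BLR91] and [Nek18].

### 1.3. Notations and conventions

- Put $\Gamma=\mathrm{Gal}(\overline F/F)$. Let $\mathsf c$ be complex conjugation and $\epsilon$ the $\ell$-adic cyclotomic character. Frobenius elements are arithmetic.
- $E\subset\overline{\mathbb Q}_\ell$ is a finite extension of $\mathbb Q_\ell$, enlarged when necessary, with integers $O$ and uniformizer $\lambda$. Put $\Lambda_j=O/\lambda^j$. The letter $C$ denotes a constant independent of $j$ and of all varying levels. It may grow from line to line.
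- Let $\pi$ occur in the functions on a standard definite Shimura set of rank $N$, or in the interior cohomology of a standard indefinite Shimura variety of rank $N$ [LTXZZ, §3.2]. Put $\rho_\pi=\rho^{\mathsf c}_{\mathrm{BC}(\pi),\iota}(\lfloor N/2\rfloor)$, and call $\pi$ *simple* if $\rho_\pi$ is irreducible.
- If $\pi$ is simple, then $\mathrm{BC}(\pi)$ is relevant and $\pi$ has multiplicity one. Moreover, $\rho_\pi$ is pure, is de Rham with $N$ consecutive Hodge–Tate weights, and is compatible with $\pi$ at every finite place [LTXZZ, Propositions 3.2.4 and C.3.1].

For $N\times N$ matrices $x_1,\dots,x_{N^2}$ over a commutative ring, let $G=(\mathrm{tr}\,x_ax_b)$, with adjugate $G^*$ and *Gram determinant* $\Delta=\det G$. Over a field, $\Delta\neq0$ exactly when the $x_a$ form a basis. Every matrix $x$ satisfies the polynomial identity
$$\Delta x=\sum_{a,b}G^*_{ab}\,\mathrm{tr}(xx_a)\,x_b.\tag{1.1}$$

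## 2. Galois cohomology and Selmer groups

In this section, we introduce limits of torsion Galois representations and show that their Selmer groups persist in codimension one.

### 2.1. Limit representations

Fix a nonprincipal ultrafilter on $\mathbb N$, to which "almost all $m$" refers. Put $\mathbf\Gamma=\Gamma^{\mathbb N}$. A *level* is a sequence $S=(S_m)$ of finite sets of places of $F^+$, of bounded cardinality, containing the $\ell$-adic places. Let $A$ be $O$ or $O[[x_1,x_2]]$.

A function $u$ from $\mathbf\Gamma$ to a finitely generated $A$-module *has level $S$* if the following holds. Modulo each open ideal $\mathfrak a$, there are continuous functions $u_m$ on $\Gamma_{F,S_m}$ such that, for every $\sigma=(\sigma_m)$, we have $u(\sigma)\equiv u_m(\sigma_m)$ for almost all $m$. If $u$ is a representation or a cocycle, then so is $u_m$ for almost all $m$, since a sequence of failures would be a failure for $u$. We use this principle freely.

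A *limit representation* is a representation of some level on a finite free $A$-module, whose residual representations are independent of $m$. Representations of $\Gamma$, such as $\epsilon$, give examples. For a fixed place $w$, the group $\Gamma_{F_w}$ is topologically finitely generated. So on its diagonal copy, a limit representation or cocycle agrees modulo $\mathfrak a$ with $u_m$ for almost all $m$.

Letting the precision grow slowly with $m$ gives two further facts. First, the image of a limit representation is closed. Second, by the Chebotarev theorem, every element of the image is attained by a sequence of Frobenius elements at places split over $F^+$, avoiding any prescribed finite sets.

### 2.2. Local conditions above $\ell$

For each $w\mid\ell$, fix a finite extension $L_w/F_w$. A finite $\mathbb Z_\ell[\Gamma_{F_w}]$-module is *good* if it is a subquotient of a lattice in a representation that is semistable over $L_w$ with Hodge–Tate weights in $[-n,n]$. Good modules are stable under subquotients and finite sums. A cocycle is *good* if the extension of $\mathbb Z/\ell^k$ that it defines is good for large $k$.

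By Liu's theorem [Liu07], a lattice whose finite quotients are all good spans a representation that is semistable over $L_w$ with weights in $[-n,n]$. A de Rham extension of semistable representations is semistable [Ber02]. Thus, for such a lattice $T$ and a cocycle $c$ with values in $T$,
$$c\text{ is good modulo every }\lambda^j\iff[c]\in H^1_g(F_w,T[1/\ell]).\tag{2.1}$$

### 2.3. Selmer groups in families

Let $T$ be a limit representation of level $S$ over $O$, and put $V=T[1/\ell]$. Let $\mathrm{Sel}(V)\subseteq H^1(\mathbf\Gamma,V)$ be the span of the cocycles of level $S$ that lie in $H^1_g(F_w,V)$ for all $w\mid\ell$.

**Definition 2.3.1.** We call $T$ *regular* if:

- **(R1)** its finite quotients are good at all $w\mid\ell$, and $V^{\mathsf c}\simeq V^\vee(1)$;
- **(R2)** for every sequence of places $w_m$ above $S_m$, the group $\prod_m\Gamma_{F_{w_m}}$ fixes no nonzero vector of $V$;
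- **(R3)** $H^1_g(F_w,V)=H^1_f(F_w,V)$ for all $w\mid\ell$.

**Proposition 2.3.2.** *Let $T_A$ be a limit representation of level $S$ over $A=O[[x_1,x_2]]$. Assume that its finite quotients are good and that its specializations $T_x$ satisfy (R1). Suppose that $T_x$ is regular and $\mathrm{Sel}(V_x)\neq0$ at $x=0$.*

*Then $T_x$ is regular near $0$. After possibly exchanging the coordinates, there are points $x$ arbitrarily near $0$ with*
$$\mathrm{Sel}(V_x)\neq0,\qquad x_1\neq0,\qquad E(x)=\mathbb Q_\ell(x_1^2).$$

*Proof.* Let $\nu$ be the rank, $d=[F^+:\mathbb Q]$, and $u$ the number of $\ell$-adic places of $F$. Up to the ultrafilter, (R2) involves finitely many sequences, and each is checked on finitely many group elements. So it holds near $0$.

For a finite $A$-module $M$, let $Z(M)$ be the module of cocycles of level $S$ in $T_A\otimes M$. If $\mathfrak aM=0$, it is the ultraproduct of the modules $Z^1(\Gamma_{F,S_m},T_m\otimes M)$. Since $\Gamma_{F,S_m}$ has $\ell$-cohomological dimension at most $2$, each of these is, functorially in $M$, the kernel of a matrix $M^a\to M^b$. Here $a$ and $b$ are the dimensions of $Z^1$ and $H^2$ for the residual representation. They are bounded because $|S_m|$ is, and the Euler characteristic formula gives $a-b=(d+1)\nu$. Passing to the limit, we obtain an $A$-module $\Xi$ with $a$ generators and $b$ relations such that $Z(M)=\mathrm{Hom}_A(\Xi,M)$.

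Likewise, the local cocycles at all $w\mid\ell$ are represented by a finitely generated module $\Xi_\ell$. The stability properties of good modules show that the good cocycles are represented by a quotient $\Xi^g_\ell$. Let $\Xi^g$ be the quotient of $\Xi$ by the image of $\ker(\Xi_\ell\to\Xi^g_\ell)$. By (R2) and (2.1), at a closed point $x$ of $\mathrm{Spec}\,A[1/\ell]$ near $0$, the fibers of $\Xi_\ell$, $\Xi^g_\ell$ and $\Xi^g$ have dimensions
$$(u+2d)\nu,\qquad u\nu+\sum_{w\mid\ell}\dim H^1_g(F_w,V_x),\qquad\nu+\dim\mathrm{Sel}(V_x).$$

Local duality and (R1) give $\sum_w\dim H^1_f(F_w,V_x)=d\nu$. So the second dimension is at least $(u+d)\nu$, with equality at $0$. By semicontinuity, equality holds near $0$. This proves (R3) there. It also shows that $\ker(\Xi_\ell\to\Xi^g_\ell)$ is locally free of rank $d\nu$.

Coboundaries give a map $\Xi^g\to T_A^\vee$, which is surjective near $0$. Its kernel is therefore, locally, the cokernel of a square matrix of size $a-\nu=b+d\nu$. The determinant vanishes at $0$. Hence $\mathrm{Sel}(V_x)\neq0$ along an irreducible curve through $0$.

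We may assume that $x_1$ is nonconstant on this curve. Take a point near $0$ at which $x_1$ is an étale coordinate, with residue field $E'$. The nearby $E'$-points are parametrized by $x_1$ in a disc of $E'$. This disc contains nonzero elements whose squares lie in no proper subfield over $\mathbb Q_\ell$. ∎

## 3. Cohomology of unitary Shimura varieties

In this section, $X$ is a standard indefinite Shimura variety of rank $N\geq2$ and neat decomposable level. Put $d=N-1$, $r=\lfloor N/2\rfloor$ and $\overline X=X_{\overline F}$. We describe its cohomology up to errors that do not depend on the hermitian space or on the level.

### 3.1. The Galois action

The following statement is [LTXZZ, Hypothesis 3.2.10]. For $F^+\ne\mathbb Q$, it is attributed there to work of Kisin, Shin and Zhu. We give a proof valid for every $F$.

**Proposition 3.1.1.** *If $\pi$ is simple, the multiplicity space $W$ of $\pi^\infty$ in $H^d(\overline X,\overline{\mathbb Q}_\ell(r))$ is isomorphic to $\rho_\pi$.*

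*Proof.* By [LTXZZ, Proposition C.3.1], each of the $N$ relevant discrete series contributes once. So $W$ has dimension $N$ and $N$ distinct Hodge types. By comparison, it has $N$ distinct Hodge–Tate weights at one embedding.

The congruence relation says that, at almost every place, Frobenius on $W$ is annihilated by the Hecke polynomial. This polynomial is the characteristic polynomial of Frobenius on $\rho_\pi$. The relation is proved for Shimura varieties of abelian type in [DHKZ, §1.4 and §5.6].

Let $G$ be the Zariski closure of the image of $\Gamma$ on $W^{\rm ss}\oplus\rho_\pi$. By density, for every $g\in G$, each eigenvalue on $W$ is an eigenvalue on $\rho_\pi$. By Sen's theorem [Sen73], a maximal torus has $N$ distinct weights on $W$. Hence both representations have the same weights, each with multiplicity one.

Choose a regular cocharacter that takes its maximum at a unique weight $\mu$. For the Borel subgroup it defines, $\mu$ is the highest weight of an irreducible $G^\circ$-module $U$ occurring once on each side. Let $g\in G$ normalize the Borel pair and fix $\mu$. Averaging gives a cocharacter $\nu$ that commutes with $g$ and still has its unique maximum at $\mu$. Comparing the eigenvalues of $g\nu(z)$ as functions of $z$ shows that $g$ acts by the same scalar on the two $\mu$-lines.

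The two copies of $U$ are therefore isomorphic as representations of the stabilizer of $U$ in $G$. As $\rho_\pi$ is induced from $U$, it embeds in $W^{\rm ss}$. The dimensions agree, so $W\simeq\rho_\pi$. ∎

### 3.2. Annihilation below the middle degree

Fix an odd prime $p_0\neq\ell$ that splits completely in $F$ and above which the level is hyperspecial. At one place above $p_0$, let $\mathtt T_a$ be the standard Hecke operators of $\mathrm{GL}_N(\mathbb Q_{p_0})$. Put
$$h(Y)=\sum_a(-1)^ap_0^{a(a-1)/2}\mathtt T_aY^{N-a},\qquad\mathtt R=\mathrm{Res}\big(h(Y),h(p_0Y)\big)^{N-1}.$$
Write $t^\vee$ for the adjoint of a Hecke operator $t$. By temperedness, $\mathtt R\mathtt R^\vee$ has a nonzero eigenvalue on every simple $\pi$.

**Lemma 3.2.1.** *The operator $\mathtt R$ kills $H^i(\overline X,\Lambda_j)$ for all $i<d$ and all $j$.*

*Proof.* We use the smooth model at $p_0$ of [RSZ20, §4], whose geometry is that of [HT01]. Its geometric special fiber $Y$ has the same cohomology as $\overline X$ [LS18]. It carries a one-dimensional $p_0$-divisible group $\mathcal G$ of height $N$. Let $Y_k$ be the locus where the connected part of $\mathcal G$ has height $k$.

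In the minimal compactification, $Y_1$ together with the cusps is the nonvanishing locus of the Hasse invariant, so it is affine [Lan13]. The derived direct image of $\Lambda_j[d]$ from $Y$ lies in nonnegative perverse degrees. Artin's vanishing theorem now shows that
$$H^i(Y,\Lambda_j)\to H^i(Y_{\geq2},\Lambda_j)$$
is injective for $i<d$. Moreover, $Y_{\geq2}$ is proper.

The operator $\mathtt T_a$ is the finite flat correspondence given by subgroups of $\mathcal G[p_0]$ of order $p_0^a$. It preserves the strata. On the perfection of $Y_k$, let $\mathtt F$ be division by the connected subgroup of order $p_0$. Let $\mathtt E_b$ be the sum over étale subgroups of $\mathcal G[p_0]$ of order $p_0^b$. These operators commute. Counting subgroups in a lift to characteristic zero gives the multiplicities, and so on $H^*_c(Y_k,\Lambda_j)$ we have
$$\mathtt T_a=\sum_{i+b=a}\binom ki_{p_0}p_0^{(k-i)b}\,\mathtt F^i\mathtt E_b.$$
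By the Gauss binomial formula, $h$ has the roots $\mathtt F,p_0\mathtt F,\dots,p_0^{k-1}\mathtt F$. So the resultant kills $H^*_c(Y_k,\Lambda_j)$ for each of the $N-1$ values $k\geq2$. ∎

### 3.3. Torsion eigenclasses

Let $\phi$ be a $\Lambda_j$-valued character of the spherical Hecke algebra away from a finite set of places not above $p_0$. Let $T_\phi=\Lambda_j^N$ be a continuous $\Gamma$-module whose Frobenius traces are given by $\phi$, in the normalization of $\rho_\pi$. Suppose that $\phi(\mathtt R\mathtt R^\vee)$ divides $\lambda^c$, and that the image of $O[\Gamma]$ contains $\lambda^c\mathrm{End}(T_\phi)$.

**Proposition 3.3.1.** *There is a constant $C$, depending only on $N$ and $c$, with the following properties.*

1. *There is a Hecke operator $t$ with $\phi(t)\mid\lambda^C$ such that $t^\vee$ kills $H^i(\overline X,O)$ for $i\neq d$.*
2. *There is a $\Gamma$-stable lattice $H$ in a sum of representations $\rho_\pi$, with $\pi$ simple of the given level, together with a $\Gamma$-map $H\to H^d_c(\overline X,O(r))$. For every $\phi$-eigenclass $y\in H^d_c(\overline X,\Lambda_j(r))$, the class $\lambda^Cy$ lies in the sum of the images of composites of $\Gamma$-maps*
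$$T_\phi\to H/\lambda^j\to H^d_c(\overline X,\Lambda_j(r)).$$

*Proof.* Choose $x_1,\dots,x_{N^2}\in O[\Gamma]$ acting on $T_\phi$ as $\lambda^c$ times the matrix units.

Suppose first that $X$ is not proper. Its Borel–Serre boundary $\partial$ is a union of nilmanifolds, indexed by Shimura sets of the Levi subgroup $\mathrm{Res}_{F/\mathbb Q}\mathrm{GL}_1\times\mathrm U(N-2)$, whose unitary factor is definite. The Hecke action on $H^*(\partial,\Lambda_k)$ factors through the Satake map and through the action on $O$-valued functions on such a Shimura set, of sufficiently deep level at $\ell$. See [NT16, §§3–4] for this description. The latter action is semisimple after inverting $\ell$. Its eigensystems correspond to $N$-dimensional Galois representations with a one-dimensional summand, so their Gram determinants vanish.

By the Chebotarev theorem, the Gram determinant of the $x_a$ is approximated by spherical Hecke operators, to any precision, on any finite set of eigensystems. We pass to a limit in the compact image of the Hecke algebra. This gives an operator $\Delta$ that kills $H^*(\partial,O)$, acts on each $\pi$ by the Gram determinant of $\rho_\pi$, and satisfies $\phi(\Delta)=\pm\lambda^{2cN^2}$. If $X$ is proper, the same construction applies with $\partial$ empty.

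Put $t=\mathtt R\mathtt R^\vee\Delta^2$. By Lemma 3.2.1, the boundary sequence and Poincaré duality, $t$ kills $H^i_c(\overline X,\Lambda_k)$ for all $i\neq d$ and all $k$. This gives (1). It also shows that $t$ kills $H_c^{d+1}(\overline X,O)$ and the torsion of $H_c^d(\overline X,O)$.

Let $H$ be the image of $H^d_c(\overline X,O(r))$ in the part of the rational interior cohomology that belongs to simple $\pi$. It has the required form by Proposition 3.1.1. The kernel of the projection to $H$ is killed by $\Delta^2t$. So $\Delta^2t$ defines a map $H\to H^d_c(\overline X,O(r))$.

The class $ty$ lies in $H^d_c(\overline X,O(r))/\lambda^j$. Its image $y'\in H/\lambda^j$ is an eigenvector, and $y'$ maps to $\phi(\Delta^2t^2)y$. Identity (1.1) holds on $H$, with the traces acting as Hecke operators. Hence the annihilator of $T_\phi$ in $O[\Gamma]$ kills $\Delta y'$. For a basis $(e_b)$ of $T_\phi$, the maps
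$$i_b(v)=(\lambda^cv\otimes e_b^\vee)\cdot\Delta y'$$
are therefore well defined and $\Gamma$-equivariant. They satisfy $\sum_bi_b(e_b)=\lambda^c\Delta y'$, which proves (2). ∎

## 4. Arithmetic level raising and the explicit reciprocity law

In this section, we attach cohomology classes on semistable Shimura varieties to torsion eigenforms on definite unitary groups, and we compute their pairing along the diagonal. Put $\Lambda=\Lambda_j$.

### 4.1. Semistable models

Let $\mathfrak p$ be a special inert prime of $F^+$. This means that it is inert in $F$ and has degree one over an odd prime $p$ unramified in $F$. Assume $p\neq\ell$. Take a standard definite hermitian space of rank $N$, with a level that is hyperspecial above $p$ and neat away from $p$.

We use the strictly semistable scheme of [LTXZZ, §5.2], divided by the free action of the auxiliary group $\mathfrak T$. It is a model of the Shimura variety $X$ of the nearby indefinite space. We regard it over $W(\mathbb F_q)$, where $q=p^b$ and $b$ is four times the degree of the normal closure of $F$. Let $\mathrm{Fr}$ be the Frobenius of $\mathbb F_q$.

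The geometric special fiber is $M=M^\circ\cup M^\bullet$, and we put $M^\dagger=M^\circ\cap M^\bullet$. The following facts come from [LTXZZ, Theorems 5.3.4, 5.4.4 and 5.5.3, and §5.6].

- $M^\circ$ is a disjoint union of copies of $\mathbb P^{N-1}$, indexed by the definite Shimura set. The scheme $M^\dagger$ cuts out a Fermat hypersurface of degree $p+1$ in each copy.
- There is a finite map $B^\bullet\to M^\bullet$. Its source is a disjoint union of Deligne–Lusztig varieties, indexed by the Shimura set of level $K^\bullet_{\mathfrak p}$. The inverse image of $M^\dagger$ is a union of projective spaces, which map isomorphically onto the maximal rational linear subspaces of the Fermat hypersurfaces.

The cohomology of $M^\dagger$ is torsion-free and vanishes in odd degrees other than $N-2$. On $H^{N-2}$, the operator $\mathrm{Fr}$ is the scalar $q^{-(N-2)/2}$ [HM78]. We use the maps $\mathrm{inc}^?_!$ and the Hecke operators $\mathtt T^{\bullet\circ},\mathtt I^\circ$ of [LTXZZ, §5.8].

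Let $\breve F$ be the maximal unramified extension of $F_{\mathfrak p}$, with absolute Galois group $I$. Let $\mathcal K$ be the restriction to $M$ of the derived direct image of $\Lambda$ from $X_{\breve F}$, and put $\mathcal K'=\tau_{\le1}\mathcal K$. By [LTXZZ, Lemma 5.2.7],
$$H^*_c(M,\mathcal K)=H^*_c(X_{\breve F},\Lambda):=H^*(I,R\Gamma_c(\overline X,\Lambda)).$$
Purity gives a triangle, whose second arrow we call the *residue*:
$$\Lambda_M\to\mathcal K'\to(\Lambda_{M^\circ}\oplus\Lambda_{M^\bullet})(-1)[-1].\tag{4.1}$$

### 4.2. Units on Deligne–Lusztig varieties

Let $N=2r$. Each component $B$ of $B^\bullet$ is attached to a nondegenerate hermitian space of dimension $2r$ over $\mathbb F_{p^2}$. Extend scalars to $\overline{\mathbb F}_p$, with the pairing $\{\ ,\ \}$ being $p$-linear in the first variable. Let $\dashv$ denote the right orthogonal complement and $\Phi$ the $p^2$-Frobenius, so that $H^{\dashv\dashv}=\Phi H$.

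The variety $B$ is smooth and irreducible of dimension $r$. It classifies subspaces $H_1,H_2$ of dimensions $r,r-1$ with
$$H_2\subseteq H_1\cap H_1^\dashv,\qquad H_1+H_1^\dashv\subseteq H_2^\dashv.$$
For a rational Lagrangian $L$ and a rational isotropic line $v$, put $\mathsf E_L=\{H_1=L\}$ and $\mathsf D_v=\{v\subseteq H_2\}$. These are prime divisors, except that $\mathsf D_v$ is empty if $r=1$. The $\mathsf E_L$ make up the inverse image of $M^\dagger$.

**Lemma 4.2.1.** *There is a line bundle on $B$ with sections $s_v$ such that*
$$\mathrm{div}(s_v)=p^\kappa\sum_{L\supseteq v}\mathsf E_L+\sum_{v'}m(v,v')\mathsf D_{v'}.$$
*Here $\kappa\geq0$, and $m(v,v')$ depends only on the relative position of $v$ and $v'$.*

*Proof.* Put $H=H_1^\dashv$, which contains $H_2+\Phi H_2$. Consider a point outside $\bigcup\mathsf D_v$, so that $H_2$ contains no nonzero $\Phi$-stable subspace.

Suppose $r\ge2$, and put $W_k=\bigcap_{0\le i\leq k}\Phi^{-i}H_2$. We have $\dim W_0/W_1\leq1$, and $\Phi$ embeds $W_k/W_{k+1}$ in $W_{k-1}/W_k$. So the dimensions drop by exactly one until they reach zero. Thus $W_{r-2}$ is a line $\langle x\rangle$, and
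$$H_2=\langle x,\dots,\Phi^{r-2}x\rangle,\qquad H=\langle x,\dots,\Phi^{r-1}x\rangle.$$
If $r=1$, let $x$ span $H$. In both cases $\langle\Phi^rx\rangle$ is a line subbundle of the trivial bundle outside $\bigcup\mathsf D_v$. Saturate it over $B$, and let $s_v$ be the section $\{v,\cdot\}$ of its dual.

Suppose that $\{v,x\}=0$. Then $H\subseteq v^\dashv$. In $v^\dashv/v$, of dimension $2r-2$, the image of $H$ is orthogonal to the $(r-1)$-dimensional image of $H_2$. This forces $H=H_2+v$, which is $\Phi$-stable. So $H$ and $H_1$ are rational, and their intersection contains $H_2$. Since $H_2$ is not rational when $r\geq2$, we get $H_1=H$. This also holds when $r=1$, where $H=v$. Hence, outside $\bigcup\mathsf D_{v'}$, the zero set of $s_v$ is $\bigcup_{L\supseteq v}\mathsf E_L$.

The scheme $\{H_1=L\}$ is reduced. So along $\mathsf E_L$, the subspace $H_1$ agrees with $L$ to order exactly $1$, and $H$ agrees with $L$ to order exactly $p$. Over the perfection of the local ring, the vectors $\Phi^ix$ with $0\le i<r$ form a basis of $H$. Therefore $x\bmod L$ has order $p$, and $\Phi^rx\bmod L$ has order $p^{2r+1}$. This is the least of the orders of the $s_v$ with $v\subseteq L$. These orders are all equal, by equivariance under the stabilizer of $L$. Equivariance also gives the assertion about $m(v,v')$. ∎

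### 4.3. A computation in the Iwahori–Hecke algebra

Number the types of vertices in the building of $\mathrm U(2r)(\mathbb Q_p)$ by $0,\dots,r$, with $\bullet$ of type $0$ and $\circ$ of type $r$. At a vertex of type $0$, the edges of types $\{0,1\}$ and $\{0,r\}$ correspond to the lines $v$ and the Lagrangians $L$.

For $\xi\in O^\times$, let $\mathcal H$ be the affine Hecke algebra over $O$ of type $\widetilde C_r$, with generators $T_0,\dots,T_r$ and parameters $\xi,\xi^2,\dots,\xi^2,\xi$. If $p\equiv\xi\pmod{\lambda^j}$, then $\mathcal H/\lambda^j$ is the Iwahori–Hecke algebra at $\mathfrak p$.

For a nonempty set $J$ of types, let $e_J\in\mathcal H[1/\ell]$ be the idempotent of the trivial character of $\langle T_i:i\notin J\rangle$. Let $e_\Omega$ be the idempotent of the character $T_0\mapsto-1$, $T_i\mapsto\xi^2$ of $\langle T_0,\dots,T_{r-1}\rangle$. Their denominators are polynomials in $\xi$ that do not vanish at $\xi=1$.

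Let $\alpha=(\xi,\alpha_2,\dots,\alpha_r)\in(O^\times)^r$. The word *generic* will mean outside a proper Zariski closed set of such tuples, depending only on $r$ and $b$. In particular, we require that the idempotents exist, that $\xi^b\neq1$, and that $\alpha_i\ne-1$.

Let $\mathcal U$ be the universal $\mathcal H$-module generated by a vector $f$ on which $\langle T_0,\dots,T_{r-1}\rangle$ acts by the trivial character and the center acts by the Satake parameter $\{\alpha_i^{\pm1}\}$. It is finite over $O$, by Bernstein's presentation [Lus89].

**Lemma 4.3.1.** *For generic $\alpha$, there is $g\in e_{0,1}\,\mathcal U[1/\ell]$ such that $e_i\mathcal Hg=0$ for every type $i$, and $e_\Omega g=e_\Omega e_0f$.*

*Proof.* Every simple module with central character $\alpha$ is a constituent of the principal series. Since $\alpha_1=\xi$, induction in stages filters the principal series by two modules $\mathcal S$ and $\mathcal T$. They are induced from the Steinberg and the trivial character of the rank one factor $\mathrm U(2)$, together with $\alpha_2,\dots,\alpha_r$. They vary in algebraic families, which we examine at $\xi=1$.

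There $\mathcal H$ is the group algebra of $D^r\rtimes\mathfrak S_r$, where $D=\langle s,s'\rangle$ is infinite dihedral. The generator $T_0$ is $s$ in the first factor, and $T_r$ is $s'$ in the last. We have
$$\mathcal S=\mathrm{Ind}(\mathrm{sgn}\boxtimes\sigma_2\boxtimes\dots\boxtimes\sigma_r),\qquad\mathcal T=\mathrm{Ind}(1\boxtimes\sigma_2\boxtimes\dots\boxtimes\sigma_r),$$
with $\sigma_i$ two-dimensional. Take the $\sigma_i$ unitary, irreducible and pairwise distinct. Then:

- $\mathcal S$ and $\mathcal T$ are absolutely simple.
- $e_i\mathcal S=0$, because each vertex stabilizer contains $s$ or $s'$ in every factor.
- $e_\Omega\mathcal T=0$, whereas $e_\Omega\mathcal S$ is a line. It is spanned by the symmetrization of $1\otimes u_2\otimes\dots\otimes u_r$, where $su_i=-u_i$.
- Each $u_i$ has a nonzero $s'$-invariant component, so $e_{0,1}$ does not kill this line. By unitarity, $e_\Omega e_{0,1}e_\Omega\neq0$ on $\mathcal S$.

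Ranks of idempotents are constant in families, and the other conditions are open. So all of this persists for generic $\alpha$.

The space $e_r\mathcal U[1/\ell]$ is spanned by the generator $f$. Hence $\mathcal U[1/\ell]$ surjects onto $\mathcal T$, and every constituent of the kernel $\mathcal U'$ is $\mathcal S$. It follows that $e_\Omega e_0f\in e_\Omega\mathcal U'$, and that $e_\Omega e_{0,1}$ is invertible on $e_\Omega\mathcal U'$. Take $g=e_{0,1}x$, where $x\in e_\Omega\mathcal U'$ solves $e_\Omega e_{0,1}x=e_\Omega e_0f$. ∎

### 4.4. Classes in even and odd rank

**Proposition 4.4.1.** *Let $N=2r$, and let $\alpha$ be generic. There is a constant $C$, independent of $j$, $\mathfrak p$ and the level, with the following property whenever $p\equiv\xi\pmod{\lambda^j}$.*

*To each $\Lambda$-valued function $f$ on the Shimura set with Satake parameter $\alpha\bmod\lambda^j$ at $\mathfrak p$, one can attach a class $y(f)\in H_c^{2r-1}(M,\mathcal K'(r))$. The assignment is linear and commutes with the Hecke operators away from $p$. The residue of $y(f)$ is $u\mathfrak d$, where $u\mid\lambda^C$ and*
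$$\mathfrak d=(\mathfrak d^\circ,\mathfrak d^\bullet)=\big(\mathrm{inc}^\circ_!(\mathtt I^\circ f),\ (p+1)\,\mathrm{inc}^\bullet_!(\mathtt T^{\bullet\circ}f)\big).$$

*Proof.* The function $f$ defines a map from $\mathcal U$ to functions of Iwahori level. Only finitely many identities in $\mathcal U[1/\ell]$ are used below. We multiply them by a fixed power of $\lambda$, so that they hold in $\mathcal U$ without denominators, and then specialize. Factors that are values at $p$ of fixed polynomials not vanishing at $\xi$ divide $\lambda^C$. All these factors are absorbed in $u$.

*Step 1: the difference on $M^\dagger$.* Put $\delta=\mathfrak d^\bullet|_{M^\dagger}-\mathfrak d^\circ|_{M^\dagger}$. Let $\mathrm{cl}$ be the cycle class map from functions on edges of type $\{0,r\}$ to $H^{2r-2}(M^\dagger,\Lambda(r-1))$. The middle cohomology of a Fermat hypersurface is the sum of the trivial and the Tate–Thompson representations of the finite unitary group. The latter corresponds to $e_\Omega$ [LTXZZ, Proposition C.2.1]. So $\mathrm{cl}=\mathrm{cl}\circ(e_r+e_\Omega)$.

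We have $\mathfrak d^\bullet|_{M^\dagger}=(p+1)\mathrm{cl}(\mathtt T^{\bullet\circ}f)$. On each hypersurface, $\mathfrak d^\circ|_{M^\dagger}$ is the invariant class with the same degree. Hence $\delta$ has degree zero on each hypersurface, and
$$\delta=(p+1)\,\mathrm{cl}(e_\Omega\mathtt T^{\bullet\circ}f).$$

*Step 2: a class with residue $u\delta$.* Regard the element $g$ of Lemma 4.3.1 as a function on edges of type $\{0,1\}$. Since $e_0g=0$, we have $\sum_vg(v)=0$ on each component $B$. The formal product $\prod_vs_v^{g(v)}$ therefore has a Kummer class in $H^1(-,\Lambda(1))$ on the complement of the $\mathsf D_v$ and $\mathsf E_L$.

The direct image of $\mathsf D_v$ in $M^\bullet$ depends only on the corresponding vertex of type $1$. Indeed, for two components at that vertex, both divisors are the same component of their fiber product over $M^\bullet$, by [LTXZZ, Theorem 5.7.7(1)] for $\mathrm{Hk}_1$. By Lemma 4.2.1 and $e_1\mathcal Hg=0$, the total coefficient of this cycle in the direct image of the divisor is zero. Here $m(v,v')$ is an integral combination of at most three fixed operators, so its dependence on $p$ is harmless.

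Let $Y$ be the image of $B^\bullet$, and $Y'$ the image of all these divisors. The Kummer classes push forward to $H^{\rm BM}_{2r-1}(Y\setminus Y')$, and their boundary in $Y'\setminus M^\dagger$ vanishes. As $\dim Y'=r-1$, they extend uniquely to $Y\setminus M^\dagger$.

Let $\mathcal L$ be the derived direct image of $\Lambda$ from $M^\bullet\setminus M^\dagger$ to $M^\bullet$. Since $Y$ is proper, we obtain a class
$$\omega\in H^{2r-1}_c(M^\bullet,\mathcal L(r)).$$
Its residue along $M^\dagger$ is $\pm p^\kappa\,\mathrm{cl}(h)$, where $h(L)=\sum_{v\subseteq L}g(v)$. The function $h$ is a multiple of $e_{0,r}g$, and $\mathtt T^{\bullet\circ}f$ is a multiple of $e_0f$. Since $e_rg=0$ and $e_\Omega g=e_\Omega e_0f$, this residue is $u\delta$. The construction of $\omega$ commutes with Hecke correspondences away from $p$.

*Step 3: gluing.* The nearby cycles are constant on $M^\bullet\setminus M^\dagger$, which gives a map $\mathrm{sp}\colon\mathcal K'\to\mathcal L$. It maps (4.1) to the triangle
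$$\Lambda_{M^\bullet}\to\mathcal L\to\Lambda_{M^\dagger}(-1)[-1].$$
Locally, $p$ is the product of equations of the two components, and $\mathrm{sp}$ kills the Kummer class of $p$. So the induced map on the third terms is the difference of the two restrictions. The same holds with $M^\circ$ in place of $M^\bullet$.

The obstruction to lifting $u\mathfrak d$ lies in $H^{2r}_c(M,\Lambda(r))$. On each component, it restricts to the Gysin image of $\pm u\delta$. This vanishes on $M^\bullet$ by Step 2, and on $M^\circ$ because $\delta$ has degree zero. As $H^{2r-1}(M^\dagger)=0$, the obstruction vanishes. For the same reason, $H_c^{2r-1}(M)\to H^{2r-1}_c(M^\bullet)$ is surjective. So there is a lift $y$ of $u\mathfrak d$ with $\mathrm{sp}(y)=\omega$.

We have $H^{2r-3}(M^\dagger)=H^{2r-1}(M^\circ)=0$. Hence $y$ is unique up to the image of $H^{2r-2}(M^\dagger,\Lambda(r))$, on which $\mathrm{Fr}$ acts by $q$. Thus $y(f)=(\mathrm{Fr}-q)y$ is canonical, and therefore linear and Hecke-equivariant. Its residue is $(1-q)u\mathfrak d$. ∎

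**Lemma 4.4.2.** *Let $N=2r+1$. There is a linear map $f\mapsto y(f)\in H_c^{2r}(M,\Lambda(r))$, commuting with the Hecke operators away from $p$, such that $y(f)|_{M^\circ}=0$ and*
$$y(f)|_{M^\bullet}=(1-q^{1/2})\big(\mathrm{inc}^\dagger_!(\mathtt I^\circ f)+(p+1)^2\,\mathrm{inc}^\bullet_!(\mathtt T^{\bullet\circ}f)\big).$$

*Proof.* By [LTXZZ, Proposition 5.8.6], the restriction of the class in parentheses to $M^\dagger$ has degree $-(p+1)^2\mathtt I^\circ f+(p+1)^2\mathtt I^\circ f=0$. It is therefore zero, by the weak Lefschetz theorem. So this class and the zero class on $M^\circ$ come from a class on $M$. That class is unique up to $H^{2r-1}(M^\dagger,\Lambda(r))$, on which $\mathrm{Fr}$ acts by $q^{1/2}$. Now apply $\mathrm{Fr}-q^{1/2}$. ∎

### 4.5. The reciprocity law

Take a standard definite space of rank $n$ and its sum with a line of norm one. Let $G_n\subset G_{n+1}$ be their unitary groups, with levels $K_n\subseteq K_{n+1}$ as in §4.1. Let $X_0$ and $X_1$ be the resulting Shimura varieties of ranks $n_0$ and $n_1$. Let $Z$ be the one of rank $n$, mapped diagonally to $X_0\times X_1$. The *period* of functions $f_0,f_1$ on the two Shimura sets is
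$$\mathcal P(f_0,f_1)=\sum_{h\in G_n(F^+)\backslash G_n(\mathbb A^\infty_{F^+})/K_n}f_0(h)f_1(h).$$

**Theorem 4.5.1.** *Fix a generic $\alpha$ with $r=r_0$, and fix $\beta_1,\dots,\beta_{r_1}\in O^\times\setminus\{1\}$. Suppose that $p\equiv\xi\pmod{\lambda^j}$. Let $f_0,f_1$ be $\Lambda$-valued eigenfunctions with Satake parameters $\{\alpha_i^{\pm1}\}$ and $\{1,\beta_i^{\pm1}\}$ at $\mathfrak p$. Then, in $H^1(I,\Lambda(1))=\Lambda$,*
$$\mathrm{Tr}_Z\big(y(f_0)\cup y(f_1)\big)=u\,\mathcal P(f_0,f_1),$$
*where $u\mid\lambda^C$ and $C$ is independent of $j$, $\mathfrak p$ and the levels.*

*Proof.* The two maps from the model of $Z$ are finite and respect the components $\circ$ and $\bullet$ [LTXZZ, §5.10]. The pullbacks of these divisors add up to $\mathrm{div}(p)$, so they are reduced. Residues therefore commute with pullback.

For a class of degree $2n-1$ on the special fiber of $Z$ with coefficients in $\mathcal K'(n)$, the trace is, up to sign, the sum of the degrees of its residues. Indeed, for dimension reasons such a class comes from the compactly supported cohomology of the smooth locus. There it is the cup product of its residue with the Kummer class of $p$.

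As $y(f_1)$ vanishes on the component $\circ$, the left side is a divisor of $\lambda^C$ times
$$\int_{Z^\bullet}\mathrm{inc}^\bullet_!(\mathtt T^{\bullet\circ}f_0)\cup\big(\mathrm{inc}^\dagger_!(\mathtt I^\circ f_1)+(p+1)^2\mathrm{inc}^\bullet_!(\mathtt T^{\bullet\circ}f_1)\big).$$
The first geometric reciprocity law [LTXZZ, Theorem 5.11.5(3)], valid for all coefficients prime to $p$, evaluates this as $\mathcal P(\mathtt I^\circ f_0,\mathtt T^\circ f_1)$. By [LTXZZ, Propositions B.3.5(1) and B.4.3(2)], the two Hecke operators act by
$$p^{r_0^2}\prod_i(\alpha_i+\alpha_i^{-1}+2)\qquad\text{and}\qquad p^{r_1^2+r_1}\prod_i(\beta_i+\beta_i^{-1}-2).$$
Both divide $\lambda^C$. ∎

## 5. Deformation of a counterexample

In this section, we assume that Theorem 1.1.3 fails, and we enlarge the Galois image of the counterexample. Objects are indexed by their rank $N\in\{n,n+1\}$.

### 5.1. Systems

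By the Gan–Gross–Prasad conjecture, in the form of [LTXZZ, Lemma 8.2.1], there are groups $G_n\subset G_{n+1}$ as in §4.5, levels $K_n\subseteq K_{n+1}$, and eigenforms for $\Pi_0,\Pi_1$ with nonzero period. Choose a finite set $\Sigma$, containing the ramified and the $\ell$-adic places, outside which the levels are hyperspecial. Shrink the levels so that they are neat at a place of $\Sigma$. Fix $p_0$ as in §3.2, away from $\Sigma$.

Choose the fields $L_w$ of §2.2 so that $\rho_\pi$ is semistable over $L_w$ for every simple $\pi$ with the given level at $\ell$. This is possible because tempered representations of bounded level are induced from finitely many discrete series, up to unramified twist.

An *auxiliary place of type $N$* is a sequence of places $w_m$ split over $F^+$, not above $\Sigma$ or $p_0$, with $\|w_m\|\to1$ in $\mathbb Z_\ell$. It comes with the following data:

- an Iwahori subgroup of $G_N$ at $w_m$, and a hyperspecial subgroup of the other group;
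- the map $\delta_m$ from this Iwahori subgroup to the maximal $\ell$-quotient of the multiplicative group of the residue field, given by the first diagonal entry;
- a generator of that quotient, and a number $\chi\in1+\lambda O$.

Modulo any $\lambda^j$, the number $\chi$ defines a character of the quotient for almost all $m$.

Given finitely many auxiliary places, let $S_m$ consist of them and $\Sigma$. Let $K_{N,m}$ be the resulting levels, and $K^1_{N,m}$ the common kernel of the maps $\delta_m$. Consider the $\Lambda_j$-valued functions on $G_N(F^+)\backslash G_N(\mathbb A^\infty_{F^+})$ that transform under $K_{N,m}$ by the given character. By neatness they form a free $\Lambda_j$-module.

Take the ultraproduct over $m$, and then the limit over $j$. The result is a topologically free $O$-module $\mathbf M_N$. The construction also works over $O[[x_1,x_2]]$, and it commutes with change of coefficients. Periods of level $K^1_{n,m}\cap K^1_{n+1,m}$ give a pairing $\mathcal P\colon\mathbf M_n\times\mathbf M_{n+1}\to O$.

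Sequences of integral Hecke operators of level $K^1_{N,m}$ that commute with $K_{N,m}$ act on $\mathbf M_N$. Call a primitive vector $f$ *isolated* if there are such a sequence $\theta$ and $\mu\neq0$ with
$$\theta f=\mu f,\qquad\theta\,\mathbf M_N\subseteq Of+\mu\lambda\,\mathbf M_N.$$
The $\mu$-eigenspace of $\theta$ is then $Of$. So $f$ is an eigenvector of every operator that commutes with $\theta$.

Let $\mathbb T_m$ be the algebra generated by $K_{N,m}$ and the spherical operators outside $S_m$, acting on $O$-valued forms of level $K^1_{N,m}$. By the Chebotarev theorem, the traces of the $\rho_\pi$ define a function $\Gamma\to\mathbb T_m$. An isolated vector is an eigenvector for $\prod_m\mathbb T_m$, so it defines a function $\mathrm{tr}_f$ on $\mathbf\Gamma$ of level $S$.

**Definition 5.1.1.** A *system* consists of finitely many auxiliary places, isolated vectors $f_N\in\mathbf M_N$, and limit representations $T_N$ of level $S$ with traces $\mathrm{tr}_{f_N}$. Put $V_N=T_N[1/\ell]$, $T=T_n\otimes T_{n+1}$ and $V=T[1/\ell]$. We require that:

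1. $\mathcal P(f_n,f_{n+1})\neq0$ and $\mathtt R\mathtt R^\vee f_N\neq0$;
2. $\ker\epsilon\subset\mathbf\Gamma$ acts absolutely irreducibly on each $V_N$;
3. $T$ is regular and $\mathrm{Sel}(V)\neq0$;
4. at each auxiliary place of type $N$, some Frobenius element has distinct eigenvalues on $V_N$.

The counterexample gives a system with no auxiliary places. To see this, take each $f_N$ in an irreducible automorphic representation. By multiplicity one and the Jacobson density theorem, a multiple of a projector onto $Ef_N$ is a Hecke operator, so $f_N$ is isolated. Regularity follows from purity of weight $-1$ at all finite places. Finally, $V$ is the $\mathsf c$-conjugate of the representation in Theorem 1.1.3, and conjugation preserves Selmer groups.

**Lemma 5.1.2.** *Let $A$ be $O$ or $O[[x_1,x_2]]$. Let $f$ be a primitive eigenvector over $A$, and let $T_f$ be a limit representation with trace $\mathrm{tr}_f$. Suppose that some Gram determinant of $T_f$ is a unit in $A[1/\ell]$.*

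*Then, modulo any open ideal and for almost all $m$, the representation $T_f$ is a quotient of a lattice in a sum of $\rho_\pi$, with $\pi$ simple of level $K^1_{N,m}$. Every identity in the $\mathbb T_m$ that holds for all simple $\pi$ holds for $f$.*

*Proof.* The Gram determinant defines elements $\Delta_m\in\mathbb T_m$ that vanish on all nonsimple $\pi$. Its eigenvalue on $f$ divides $\lambda^C$. This proves the last assertion.

Suppose that $x\in O[\Gamma]$ kills $\rho_\pi$ for all simple $\pi$. Then $\Delta_m\mathrm{tr}(xx')=0$ for all $x'$. By (1.1), any sequence of such elements kills $T_f$. So, modulo an open ideal and for almost all $m$, the module $T_f$ is a module over the image of $O[\Gamma]$ in $\prod_\pi\mathrm{End}(\rho_\pi)$. This image is a lattice of the required kind. ∎

The lemma has the following consequences.

- Condition (R1) holds automatically for $T$.
- The Satake parameters of $f_N$ outside $S_m$ are given by the Frobenius action on $T_N$.
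- At an auxiliary place of type $N$, let $\tau\in\mathbf\Gamma$ be an inertia element corresponding to the chosen generator. It acts trivially on the other factor, and it has eigenvalues $\chi^{\pm1},1,\dots,1$ on $V_N$.

Since $\|w_m\|\to1$, the tame relation shows that $\tau$ commutes with Frobenius on $V_N$. By condition (4), $\tau$ acts on $V_N$ as
$$1+(\chi^{\pm1}-1)\eta,\tag{5.1}$$
where $\eta$ is a rank one eigenprojector of Frobenius.

### 5.2. Adding an auxiliary place

Call $g\in\ker\epsilon$ *$N$-generic* if it satisfies the following conditions:

- it has distinct eigenvalues on $V_N$;
- it has no eigenvalue $1$ on $V$;
- when $N=n$, the number $\det(g|V_n)\det(g|V_{n+1})$ is not an eigenvalue of $g$ on $V_{n+1}$.

**Lemma 5.2.1.** *Given a system and an $N$-generic $g$, there is a system with the same representations and one more auxiliary place. This place has type $N$ and $\chi=1$, and its Frobenius acts as $g$.*

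*Proof.* Choose $w_m$ whose Frobenius elements act as $g$ on $T_n$, $T_{n+1}$ and $\mathbb Z_\ell(1)$. We avoid $S_m$, $p_0$, and the places involved in the isolating operators. Then $q=\|w_m\|$ tends to $1$, and (R2) holds at $w_m$ and at its conjugate.

At this place we regard forms as functions of a lattice. Let $\mathcal O$ be the local ring of integers, $\varpi$ a uniformizer, and $e$ the vector fixed by $G_n$. Put $P_0=\mathcal P(f_n,f_{n+1})$.

*Step 1: levels at which the old vectors have nonzero period.* If $N=n+1$, use a flag that begins with $e$ and continues with a flag in the lattice of rank $n$. The new period is $n!\,P_0$.

Let $N=n$. For $k\geq0$, let $P_k$ be the period obtained by replacing $f_{n+1}(M\oplus\mathcal Oe)$ with
$$\sum_{v\in\varpi^{-k}M/M}f_{n+1}(M+\mathcal O(e+v)).$$
Let $U$ sum a function over the overlattices of index $q$ that have the same intersection with $e^\perp$. Let $\omega_N$ be the eigenvalue on $f_N$ of scaling by $\varpi$. Replacing $M$ by $\varpi^kM$ gives
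$$P_k=(\omega_n\omega_{n+1})^k\,\mathcal P(f_n,U^kf_{n+1}).$$

Let $\mathtt T_a$ sum over the overlattices with quotient $(\mathcal O/\varpi)^a$. Let $\mathtt T'_a$ be the part of this sum in which the projection to the line of $e$ grows. Counting lines outside a hyperplane gives $U\mathtt T_a=U\mathtt T'_a+q^a\mathtt T'_{a+1}$ for $a\le n$. Hence, by telescoping,
$$\sum_{a=0}^{n+1}(-1)^aq^{a(a-1)/2}U^{n+1-a}\mathtt T_a=0.$$
So $(P_k)$ satisfies a linear recurrence whose characteristic roots are $\omega_n\omega_{n+1}$ times the Satake parameters of $f_{n+1}$. By the last genericity condition, $1$ is not a root. As $P_0\neq0$, we have $P_k\neq P_{k-1}$ for some $k\geq1$.

Fix a primitive vector $v$ in the standard lattice $M$. For $G_n$, use a flag beginning with $v$. For $G_{n+1}$, use the stabilizer of $M+\mathcal O(e+\varpi^{-k}v)$, and translate $f_{n+1}$ accordingly. The new period is $(n-1)!\,(P_k-P_{k-1})\neq0$.

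*Step 2: an isolated refinement.* Let $\mathbf M'\supseteq\mathbf M_N$ be the new module, with $\chi=1$. Since $q\to1$, the Iwahori–Hecke algebra acts on it as $O[\mathbb Z^N\rtimes\mathfrak S_N]$. The Satake parameters of $f_N$ are distinct. So in $\mathbf M'[1/\ell]$, the vector $f_N$ is a sum of eigenvectors of $O[\mathbb Z^N]$, one for each ordering of these parameters. One of them has nonzero period. Let $f'$ be a primitive multiple of it.

Choose $u\in O[\mathbb Z^N]$ that is nonzero at the corresponding ordering and vanishes at the others. The ring $E[\mathbb Z^N]$ is Galois over its invariants away from the discriminant. Therefore a nonzero scalar multiple $t$ of a power of the discriminant has the form
$$t=\sum_ib_i\Big(\sum_{\sigma\in\mathfrak S_N}\sigma\Big)b_i',\qquad b_i,b_i'\in O[\mathbb Z^N].$$
Thus $t\mathbf M'\subseteq O[\mathbb Z^N]\mathbf M_N$. It follows that
$$ut\theta^k\,\mathbf M'\subseteq Of'+(\mu\lambda)^k\mathbf M'.$$
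The eigenvalue of $ut\theta^k$ on $f'$ is a fixed nonzero multiple of $\mu^k$. So this operator isolates $f'$ for large $k$.

Finally, multiply $u$ by a monomial so that $ut$ is a combination of dominant monomials. These are double coset operators. They extend to the level $\ker\delta_m$, with the same coset representatives, and there they commute with the Iwahori subgroup. Hence $f'$ is isolated in the required sense. ∎

### 5.3. Deforming the characters

**Proposition 5.3.1.** *Given a system and an $N$-generic $g$, there are systems with two more auxiliary places of type $N$, over finite extensions $E'$ of $E$, such that:*

- *the new $T_N$ is arbitrarily close to the old one, and the other factor is unchanged;*
- *at one of the new places, $\chi=\exp(a)$ with $a\neq0$ and $\mathbb Q_\ell(a^2)=E'$;*
- *at that place, the idempotent $\eta$ of (5.1) is arbitrarily close to an eigenprojector of $g$.*

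*Proof.* Apply Lemma 5.2.1 twice. Over $A=O[[x_1,x_2]]$, give the two new places the characters $\exp(\ell^kx_1)$ and $\exp(\ell^kx_2)$, with $k$ large. Let $\mathbf M_A$ be the resulting module. Modulo $\ell^k$, it is obtained from $\mathbf M_N$ by extension of scalars, compatibly with Hecke operators.

Lift $f_N$ to $\tilde f$, compatibly with this identification and with $x=0$, and write $\mathbf M_A=A\tilde f\oplus\mathbf M''$. The isolating operator has the form
$$\theta=\begin{pmatrix}\mu'&B\\B'&D\end{pmatrix},\qquad\mu'\equiv\mu,\quad B'\equiv0\pmod{\ell^k},\qquad D\equiv0\pmod{\mu\lambda}.$$
If $\mu^2\lambda\mid\ell^k$, the map $z\mapsto(B'+Dz)/(\mu'+Bz)$ is a contraction of $\mu^{-1}\ell^k\mathbf M''$. Its fixed point gives an eigenvector $f_A=\tilde f+z$, with eigenvalue in $\mu A^\times$. On $\mathbf M_A/Af_A$, the operator $\theta$ is divisible by $\mu\lambda$.

So $f_A$ is a Hecke eigenvector, its specializations are isolated, and it specializes to $f_N$ at $0$. Moreover,
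$$\mathrm{tr}_{f_A}\equiv\mathrm{tr}_{f_N}\pmod{\ell^{k-C}(x_1,x_2)},$$
where $C$ is independent of $k$.

Choose elements of $E[\mathbf\Gamma]$ acting on $V_N$ as the matrix units. For large $k$, their Gram determinant for $\mathrm{tr}_{f_A}$ is a unit. By (1.1), they form a basis of the quotient of $A[1/\ell][\mathbf\Gamma]$ by the kernel of the trace form. In this basis, the structure constants and the coordinates of elements of $\mathbf\Gamma$ are congruent to the old ones modulo $J=\ell^{k-C}(x_1,x_2)$.

Their $A$-span is therefore an algebra that contains the image of $\mathbf\Gamma$ and reduces to $\mathrm M_N(A/J)$. Lifting matrix units identifies it with $\mathrm M_N(A)$. We obtain a deformation of $T_N$ with trace $\mathrm{tr}_{f_A}$. Its matrix entries are linear combinations of translates of the trace, so it has level $S$.

By Lemma 5.1.2, Proposition 2.3.2 applies to its tensor product with the other factor. Specialize at a point given by that proposition, and put $a=\ell^kx_1$. Conditions (1), (2) and (4) of Definition 5.1.1 are open, so they hold when the point is near $0$. ∎

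### 5.4. Large image

For a system, let $\mathfrak n_N\subseteq\mathfrak{gl}(V_N)$ be the $E$-Lie algebra generated by the $\mathbf\Gamma$-conjugates of the idempotents $\eta$ at places of type $N$ with $\chi\neq1$. In the systems we construct, every such $\chi$ has infinite order.

**Lemma 5.4.1.** *If $\mathfrak n_N\neq0$, then over $\overline E$ we have $V_N=\bigoplus W_i$ and $\mathfrak n_N=\bigoplus\mathfrak{gl}(W_i)$. The group $\ker\epsilon$ permutes the blocks $W_i$ transitively.*

*Proof.* The socle and the invariants of $\mathfrak n_N$ are $\mathbf\Gamma$-stable. So $V_N$ is a direct sum of simple modules $W_i$, none of them trivial. A rank one idempotent is nonzero on exactly one $W_i$. Hence $\mathfrak n_N$ is a direct sum of irreducible subalgebras of the $\mathfrak{gl}(W_i)$, each containing a rank one idempotent $\eta$.

Grade such a subalgebra by $\mathrm{ad}\,\eta$. Irreducibility of $W_i$ and of its dual forces the pieces of degree $\pm1$ to be as large as possible. Together with $\eta$, they generate $\mathfrak{gl}(W_i)$. Transitivity follows from Definition 5.1.1(2). ∎

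**Proposition 5.4.2.** *There is a system with the following properties.*

1. *The elements of $\ker\epsilon$ acting trivially on $V_{n_0}$ have Zariski dense image in $\mathrm{GL}(V_{n_1})$.*
2. *The image of the elements of $\ker\epsilon$ acting trivially on $V_{n_1}$ contains an open subgroup of $\mathrm{SL}(V_{n_0})$ and a scalar of infinite order.*
3. *The symmetric or alternating form on $V_{n_0}$ given by conjugate self-duality is split over $E$.*

*Proof.* We first find a generic element for the initial system. Let $\mathfrak h$ be the Lie algebra of the image of $\Gamma$ on $V_n\oplus V_{n+1}\oplus\mathbb Q_\ell(1)$. By [Sen73], $\mathfrak h\otimes\mathbb C_\ell$ contains the Sen operator. Subtract from it its projection to the $\Gamma$-invariants, which acts on each $V_N$ by a scalar.

The difference lies in the kernel of $d\epsilon$ and has eigenvalues $\frac{1-N}2,\dots,\frac{N-1}2$ on $V_N$. So it is invertible on $V$. Exponentiating a small general element of $\mathfrak h\cap\ker d\epsilon$ gives an $(n+1)$-generic element that also has distinct eigenvalues on $V_n$. By Proposition 5.3.1, we reach a system with $\mathfrak n_{n+1}\neq0$.

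Whenever $\mathfrak n_N\neq0$, the Zariski closure of $\ker\epsilon$ in $\mathrm{GL}(V_n)\times\mathrm{GL}(V_{n+1})$ contains $\prod\mathrm{GL}(W_i)$, acting trivially on the other factor. In particular, it now contains the scalars on $V_{n+1}$. Scaling achieves the last two genericity conditions. Hence $n$-generic elements exist, and we may also arrange $\mathfrak n_n\neq0$.

Suppose that $V_N$ has more than one block. A transitive group on more than one point has an element without fixed points. So some element of $\ker\epsilon$ fixes no block. Its coset modulo $\prod\mathrm{GL}(W_i)$ contains elements with distinct eigenvalues. By density, there is an $N$-generic $g$ fixing no block.

No eigenprojector of this $g$ lies in $\mathfrak n_N$. Linear independence is an open condition, so a sufficiently small deformation in Proposition 5.3.1 strictly increases $\dim\mathfrak n_N$. After finitely many steps, $\mathfrak n_N=\mathfrak{gl}(V_N)$ for both $N$. This gives (1).

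Enlarge $E$ so that (3) holds, and apply Proposition 5.3.1 once more with $N=n_0$. Nearby nondegenerate forms are isometric, so (3) persists. Let $\mathfrak g$ be the $\mathbb Q_\ell$-Lie algebra of the image in (2). It spans $\mathfrak{gl}(V_{n_0})$ over the new field $E$, and it contains $a\eta$ with $\mathbb Q_\ell(a^2)=E$.

For $Y\in\mathfrak g$ and $k\geq1$, we have
$$\mathrm{ad}(a\eta)^{2k}Y=a^{2k}\,\mathrm{ad}(\eta)^2Y.$$
So $\mathfrak g$ contains $E\cdot\mathrm{ad}(\eta)^2Y$. The largest $E$-subspace of $\mathfrak g$ is thus a noncentral ideal of $\mathfrak{gl}(V_{n_0})$, and it contains $\mathfrak{sl}(V_{n_0})$. Then $\mathfrak g$ also contains the scalar $a/n_0$. This proves (2). ∎

## 6. Proof of the main theorems

In this section, we show that the system of Proposition 5.4.2 cannot exist. We now index its objects by $0$ and $1$ in place of $n_0$ and $n_1$. Fix a cocycle $s$ of level $S$, with values in $T$, that represents a nonzero element of $\mathrm{Sel}(V)$.

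### 6.1. Choice of a Frobenius element

**Lemma 6.1.1.** *There is $\gamma\in\mathbf\Gamma\mathsf c$, with $\xi=\epsilon(\gamma)$, such that:*

1. *the eigenvalues of $\gamma^2$ on $V_0$ are $\xi\alpha_i^{\pm1}$, where $\alpha=(\xi,\alpha_2,\dots,\alpha_{r_0})$ is generic;*
2. *its eigenvalues on $V_1$ are $1$ and $\beta_i^{\pm1}$ with $\beta_i\neq1$, and $1$ is a simple eigenvalue on $V$;*
3. *$v^*(s(\gamma^2))\neq0$, where $v^*$ generates the $\gamma^2$-invariants of $T^\vee$.*

*Proof.* Write $\gamma=g\mathsf c$, so that $\xi=-\epsilon(g)$. Let $*$ denote adjoints for the forms given by conjugate self-duality. Then $\gamma^2$ acts on $V_0$ by $\epsilon(g)g(g^*)^{-1}$, and on $V_1$ by $g(g^*)^{-1}$.

By Proposition 5.4.2(2,3), we can give $\epsilon(g)$ any value near $1$, while $g$ acts on $V_0$ as a scalar times any element near $1$ of a split maximal torus of the isometry group. So $(\xi,\alpha_1,\dots,\alpha_{r_0})$ fills a neighborhood of $(-1,\dots,-1)$ in $\mathbb Z_\ell\times E^{r_0}$. This gives (1), and we may arrange that $1$ is a simple eigenvalue on $V_0$. Condition (2) is then a nonempty Zariski open condition on the action of $g$ on $V_1$. It can be met by Proposition 5.4.2(1).

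Let $\mathbf\Gamma'$ be the kernel of the action on $V_0\oplus V_1\oplus\mathbb Q_\ell(1)$. The quotient $\mathbf\Gamma/\mathbf\Gamma'$ has a central element acting on $V$ by a scalar $z$ of infinite order. So $H^1(\mathbf\Gamma/\mathbf\Gamma',V)=0$, and $s|_{\mathbf\Gamma'}\neq0$. As $V$ is irreducible, $s(\mathbf\Gamma')$ spans $V$.

For $\sigma\in\mathbf\Gamma'$, we have
$$s((\sigma\gamma)^2)=s(\sigma)+s(\gamma\sigma\gamma^{-1})+s(\gamma^2).$$
Choose $\sigma$ with $v^*(s(\sigma))\neq0$. Conjugating $\sigma$ by a lift of the central element multiplies the first two terms by $z$ and $z^{-1}$. So for some such conjugate of $\sigma$, the element $\sigma\gamma$ satisfies (3). ∎

### 6.2. Proof of Theorem 1.1.3

Enlarge $E$ to contain the $\beta_i$. Let $i\le j$ be large integers, to be chosen in this order, and put $\Lambda=\Lambda_j$.

For almost all $m$, reduction modulo $\lambda^j$ gives eigenforms $f_{0,m},f_{1,m}$, representations of $\Gamma_{F,S_m}$ with tensor product $T_m$, and a cocycle $s_m$. Fix such an $m$. By the Chebotarev theorem, choose a special inert prime $\mathfrak p$ whose Frobenius equals $\gamma_m$ on the normal closure of the field cut out by these data and by $\epsilon\bmod\lambda^j$. Take $p$ different from $p_0$ and from the primes below $S_m$.

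Then $p\equiv\xi\pmod{\lambda^j}$, and the Satake parameters at $\mathfrak p$ are those of Theorem 4.5.1. We apply §4 with the levels $K^1_{n,m}\cap K^1_{n+1,m}$ and $K^1_{n+1,m}$. This gives eigenclasses $y_0,y_1$ such that $\mathrm{Tr}_Z(y_0\cup y_1)$ divides $\lambda^C$. Below, $C$ is independent of $i$, $j$, $m$ and $\mathfrak p$.

*The global class.* By Definition 5.1.1(1,2), Proposition 3.3.1 applies to $X_0$ and $X_1$ with a fixed constant $c$. It gives operators $t_0,t_1$ and lattices $H_0,H_1$. Put $X=X_0\times X_1$.

By the Künneth formula, the cycle $Z'=(t_0^\vee\otimes t_1^\vee)^2Z$ has trivial class in $H^{2n}(\overline X,O(n))$. Its Abel–Jacobi class, composed with the Poincaré pairing, gives
$$\tilde c\in H^1\big(F,(H_0\otimes H_1)^\vee(1)\big).$$
The Hochschild–Serre spectral sequence for $I$ is multiplicative. Hence the pairing of $y_0\otimes y_1$ with the restriction to $I$ of the Abel–Jacobi class is
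$$\pm\,\phi_0(t_0)^2\phi_1(t_1)^2\,\mathrm{Tr}_Z(y_0\cup y_1),$$
where $\phi_0,\phi_1$ are the Hecke eigensystems. This element divides $\lambda^C$.

By Proposition 3.3.1(2), some $\Gamma$-map $T_m\to(H_0\otimes H_1)/\lambda^j$ therefore carries $\tilde c$ to a class
$$c\in H^1(F,T_m^\vee(1))$$
whose restriction to $I$ is not divisible by $\lambda^C$.

*The local pairings.* We compute $\langle s_m,c\rangle_w$ modulo $\lambda^i$ at each finite place $w$.

- **At $\mathfrak p$.** The class $s_m$ is unramified. The restriction of $c$ to inertia is a $\gamma^2$-invariant element of $T^\vee/\lambda^j$. After multiplication by a fixed power of $\lambda$, it is a multiple of $v^*$, with a coefficient of bounded valuation. Up to sign, the pairing evaluates this element on $s(\gamma^2)$. By Lemma 6.1.1(3), the pairing divides $\lambda^C$.

- **Outside $S_m$ and $\mathfrak p$.** The lattice $H_0\otimes H_1$ is unramified and pure of weight $-1$. Its dual has no Frobenius invariants, so $\tilde c$ is unramified. Both $s_m$ and $c$ are therefore unramified, and the pairing is zero.

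- **Above $S_m$ but not above $\ell$.** By (R1) and (R2), the groups $H^0(F_w,T_m)$ and $H^2(F_w,T_m)$ have bounded order. By the local Euler characteristic formula, so does $H^1(F_w,T_m)$. The pairing is killed by $\lambda^C$.

- **Above $\ell$.** The extension given by the Abel–Jacobi class is a subquotient of the cohomology of the complement of $Z'$, so it is de Rham [Kis02]. By §2.2, the extension $\tilde c$ is then semistable over $L_w$, and so $c$ is good.

  The good cocycles in $T^\vee(1)/\lambda^j$ form an inverse system of finite sets, which does not depend on $m$. Choose $j$ so large that its image modulo $\lambda^i$ has stabilized. By (2.1), $c\bmod\lambda^i$ lifts to an integral class in $H^1_g(F_w,V^\vee(1))$. By (R1) and (R3), this class and $s$ both lie in $H^1_f$. These subspaces are orthogonal, so the pairing is zero modulo $\lambda^i$.

The local pairings add up to zero. The term at $\mathfrak p$ therefore divides $\lambda^C$ and is also killed by $\lambda^C$ in $\Lambda_i$. This is impossible for $i>2C$, and Theorem 1.1.3 follows. ∎

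### 6.3. Proofs of Theorems 1.1.1 and 1.1.5

For Theorem 1.1.1, the symmetric powers are automorphic by Newton and Thorne [NT]. As in [LTXZZ, Corollary 8.2.3], their base changes to $F$ are relevant, and the $L$-value in question is $L(\frac12,\Pi_0\times\Pi_1)$. By Serre's theorem [Ser68], for every $\ell$ the group $\mathrm{Gal}(\overline F/F(\zeta_{\ell^\infty}))$ acts on each Tate module through an open subgroup of $\mathrm{SL}_2(\mathbb Z_\ell)$. Hence (Irr) holds.

For Theorem 1.1.5, a square-integrable local component has an indecomposable Weil–Deligne representation. By local–global compatibility, the semisimple representation $\rho_{\Pi_\alpha,\iota}$ is then irreducible. Part (2) follows from Remark 1.1.4(1).

In the Steinberg case, the monodromy operator has a single Jordan block. So $\rho_{\Pi_\alpha,\iota}$ stays irreducible over every finite extension, and it has no nontrivial self-twist. This gives (Irr) for all $\iota$, and proves (1). ∎
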